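# Ahlfors regular measures of fractional dimension with endpoint Fourier decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mitsis asked for which $0<s<n$ there is a measure on $\mathbb R^n$ that, like the sphere, satisfies both $\mu(B(x,r))\approx r^s$ on its support and $|\hat\mu(\xi)|\lesssim|\xi|^{-s/2}$. Earlier constructions of non-integer dimension lose an unbounded factor in one of the two conditions. We construct measures with no loss for every $n\ge2$ and every $s\in[n-1,n)$. More generally, we do so for every $s\in[k,n)$ whenever $n-k$ is at most the Radon–Hurwitz number of $k$. These measures also attain the exact Stein–Tomas exponent. In the plane we give explicit examples of every dimension $1<s<2$, among them a self-affine measure of dimension $4/3$.

## 1. Introduction

Write $e(x)=e^{-2\pi \mathrm i x}$ and $\hat\mu(\xi)=\int e(\xi\cdot x)\,d\mu(x)$. Let $0<s<n$. We look for compactly supported probability measures on $\mathbb R^n$ satisfying

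$$\mu(B(x,r))\approx r^s\qquad(x\in\operatorname{supp}\mu,\ 0<r\le1),\tag{A}$$

$$|\hat\mu(\xi)|\lesssim|\xi|^{-s/2}\qquad(\xi\ne0).\tag{F}$$

Condition (A) is Ahlfors–David regularity. It implies $\int_{|\xi|\le R}|\hat\mu|^2\gtrsim R^{n-s}$ for large $R$, so (F) is the fastest decay compatible with (A). Surface measure on the sphere satisfies both conditions with $s=n-1$.

Mitsis [Mi] asked for which $s$ such measures exist; see also Mattila [Ma, Problem 20]. Fraser and Nguyen [FN, Problem 1.1] restate the question. For the related problem about sets of positive and finite Hausdorff measure, they conjecture that only integer exponents occur.

### Previous results

For non-integer $s$, the best results known to me are the following.

* Łaba and Pramanik [LP] obtained (A) on the line, with decay $|\xi|^{-s/2+\epsilon}$ for every $\epsilon>0$. Shmerkin and Suomala [SS] constructed many Ahlfors regular Salem sets in $\mathbb R^n$.
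* Körner [Kö] obtained (F) together with the upper bound in (A).
* Chen [C] obtained, for every $0<s<1$ on the line, (A) with decay $|\xi|^{-s/2}\log^{1/2}|\xi|$. He also obtained (F) with $\mu(B(x,r))\approx r^s/\log(1/r)$.
* Deterministic Salem sets come from Diophantine approximation [Ka, FH] and, recently, from Moran constructions [LSX, FWZ]. These results do not give (A) and (F).

To my knowledge, no measure satisfying both (A) and (F) was known for any non-integer $s$, in any $\mathbb R^n$.

The two conditions are the natural hypotheses for restriction theory. By the theorem of Mockenhaupt, Mitsis and Bak–Seeger [Mo, Mi, BS], (F) and the upper bound in (A) imply

$$\|\widehat{f\mu}\|_{L^q(\mathbb R^n)}\lesssim\|f\|_{L^2(\mu)}\tag{R}$$

for all $q\ge(4n-2s)/s$. This exponent cannot be lowered in general [HL, C, FHR]. The fractal examples showing this are again not known to satisfy both (A) and (F).

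### New results

If $k=2^{4a+b}c$ with $c$ odd and $0\le b\le3$, the Radon–Hurwitz number of $k$ is $\rho(k)=8a+2^b$. It satisfies $1\le\rho(k)\le k$.

**Theorem 1.** *Let $n=k+d$, where $k\ge1$ and $1\le d\le\rho(k)$. For every $s\in[k,n)$ there is a compactly supported probability measure $\mu$ on $\mathbb R^n$ satisfying (A) and (F). For this measure, (R) holds if and only if $q\ge(4n-2s)/s$.*

Taking $d=1$ gives every $s\in[n-1,n)$ in every dimension $n\ge2$. Thus **every real number $s\ge1$ occurs in Mitsis's problem**. In low dimensions the theorem gives these ranges.

| $n$ | $2$ | $3,4$ | $5,\dots,8$ | $9,\dots,16$ | $17,\dots,25$ |
|---|---|---|---|---|---|
| $s$ | $[1,2)$ | $[2,n)$ | $[4,n)$ | $[8,n)$ | $[16,n)$ |

In the plane there is a formula. Put $\varphi(u)=1+\operatorname{dist}(u,\mathbb Z)$.

**Theorem 2.** *Let $1<s<2$ and $\lambda=4^{(s-1)/(2-s)}$. Let $(m_j)$ be a bounded sequence of positive integers with $m_1\cdots m_j\approx\lambda^j$. Let $u$ be uniform on $[0,1]$ and let $a_j$ be uniform on $\{1,3,\dots,2m_j-1\}$, all independent. Then the law $\mu$ of*

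$$\Big(u,\ \sum_{j\ge1}\frac{a_j\,\varphi(2^{j-1}u)}{4^j\,m_1\cdots m_j}\Big)$$

*satisfies (A) and (F).*

If $m_j=m\ge2$ for all $j$, then $s=1+\log m/\log(4m)$. In that case $\mu$ is the equal-weight self-affine measure of the $2m$ maps

$$(u,z)\mapsto\Big(\frac u2,\ \frac{2z+a(2+u)}{8m}\Big),\qquad(u,z)\mapsto\Big(\frac{1+u}2,\ \frac{2z+a(3-u)}{8m}\Big),$$

where $a\in\{1,3,\dots,2m-1\}$. For $m=2$, four affine maps generate a Salem set of dimension $4/3$. I know of no earlier self-affine Salem set of non-integer dimension.

The theorems do not decide the remaining pairs $(n,s)$. In particular, the case $n=1$ considered in [C] remains open.

### The idea

In a random construction, $\hat\mu(\xi)$ is a sum of about $|\xi|^s$ independent terms. Bounding it at all frequencies at once costs a logarithm. The sphere behaves differently: it splits into flat caps of mass $|\xi|^{-s/2}$, and only boundedly many caps are normal to $\xi$.

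We build fractals with this second property. They are Cantor families of nearly flat sheets. The digits locating a point within its sheet, together with the digits selecting the sheet, form the digits of the *slope* at that point. Slopes are therefore exactly equidistributed at every scale.

It remains to bound the pieces that are not normal to $\xi$. In the plane, one integration by parts is enough. In general we perturb the measure slightly and gain a power on these pieces, which absorbs the logarithmic losses.

Several ingredients have precedents. Equidistributed directions give Fourier decay in Oberlin's work on Kakeya sets [O]. Random translations at every scale appear in Bluhm [B]. The rounding device below is Chen's [C]. The series in Theorem 2 is of Takagi type, and for $m_j\equiv1$ it is the classical expansion of a parabola.

### Notation and scales

Write $[m]=\{0,\dots,m-1\}$ and $\langle x\rangle=1+|x|$. Matrix norms are operator norms.

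Given integers $k\ge1$, $L\ge2$ and $s=k+\alpha$ with $0\le\alpha<k$, put $\lambda=L^{2\alpha/(k-\alpha)}$. Define $M_j=m_1\cdots m_j$ recursively, starting from $M_0=1$. Take $m_j=\lceil\lambda\rceil$ if $M_{j-1}\le\lambda^{j-1}$, and $m_j=\lfloor\lambda\rfloor$ otherwise. By induction, $\lambda^j/2\le M_j\le2\lambda^j$. Set

$$b_j=Lm_j,\qquad\ell_j=L^{-j},\qquad\delta_j=(b_1\cdots b_j)^{-1},\qquad h_j=\ell_j\delta_j.$$

A piece of generation $j$ will have length $\ell_j$, thickness $h_j$ and mass $\delta_j^k$, and its slope will be determined to within $\delta_j$. Since $L\lambda=L^{s/(k-\alpha)}$ and $L^2\lambda=L^{2k/(k-\alpha)}$,

$$\delta_j^{k}\approx h_j^{s/2}.\tag{1}$$

## 2. Proof of Theorem 2

Use the scales above with $k=1$, $L=2$ and the given sequence $(m_j)$. Then (1) holds. For $a=(a_j)$ put

$$g_a(u)=\sum_{j\ge1}h_ja_j\varphi(2^{j-1}u).$$

**Slopes.** Let $r_j(u)$ be $+1$ or $-1$ according as the $j$th binary digit of $u$ is $0$ or $1$. Put $y_j=(a_jr_j+2m_j-1)/2$. The map $(a_j,r_j)\mapsto y_j$ is a bijection onto $[2m_j]$. The function $g_a$ is Lipschitz, and almost everywhere

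$$g_a'=\frac12\sum_j\delta_ja_jr_j=-\frac12+\sum_j\delta_jy_j\in\Big[-\frac12,\frac12\Big].$$

A *piece of generation $j$* is obtained by fixing $y_1,\dots,y_j$. Equivalently, we fix $a_1,\dots,a_j$ and a dyadic interval $I$ of length $2^{-j}$. A piece has mass $\delta_j$, and on it $g_a'$ lies in an interval of length $\delta_j$. For each $j$, these slope intervals tile $[-\frac12,\frac12]$.

The function $r_i$ has fewer than $2^{i-j}$ jumps inside $I$, and $\delta_ia_i\le\delta_{i-1}$. Hence the variation of $g_a'$ on the interior of $I$ is at most

$$\sum_{i>j}2^{i-j}\delta_{i-1}=2\delta_j\sum_{i>j}\frac{M_j}{M_{i-1}}\lesssim\delta_j.\tag{2}$$

The last step uses $\lambda>1$.

**Regularity.** We have $1\le\varphi\le\frac32$ and

$$\frac32\sum_{i>j}(2m_i-2)h_i\le\frac34\sum_{i>j}(h_{i-1}-h_i)=\frac34h_j.$$

So if $a$ and $a'$ first differ at index $j$, then $h_j\le|g_a(u)-g_{a'}(u)|\le h_{j-1}$ for all $u$.

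Give the space of sequences the metric in which such $a,a'$ are at distance $h_j$. Its cylinders of generation $j$ have mass $M_j^{-1}\approx h_j^{s-1}$, so it is Ahlfors regular of dimension $s-1$. The $g_a$ are uniformly Lipschitz, so $(u,a)\mapsto(u,g_a(u))$ is bi-Lipschitz. This proves (A).

**Decay.** Suppose that a Lipschitz phase $\psi$ on an interval has $|\psi'|\ge\Lambda$ and that $\psi'$ has variation $\lesssim\Lambda$. Then $1/\psi'$ has variation $\lesssim1/\Lambda$, and integration by parts gives

$$\Big|\int e(\psi)\Big|\lesssim\Lambda^{-1}.\tag{3}$$

Let $\xi=(\eta,\tau)$ with $|\xi|\ge2$, and take $\psi(u)=\eta u+\tau g_a(u)$. If $|\eta|\ge|\tau|$, then (2) with $j=0$ and (3) give $|\hat\mu(\xi)|\lesssim|\xi|^{-1}$.

Now let $|\eta|<|\tau|$. Let $j_*$ be the largest $j$ with $h_j|\tau|\ge1$. Call a piece of generation $j$ *resonant* if its slope interval is within distance $\delta_j$ of $-\eta/\tau$. The piece of generation $0$ is resonant, parents of resonant pieces are resonant, and each generation has at most four resonant pieces.

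Split $\mu$ into the resonant pieces of generation $j_*$ and the non-resonant pieces of generations $1\le j\le j_*$ whose parents are resonant. The former have total mass at most $4\delta_{j_*}$. Each generation has boundedly many of the latter. By (2) and (3), each of these contributes

$$\lesssim M_j^{-1}(\delta_j|\tau|)^{-1}=2^j/|\tau|.$$

Since $2^{j_*}/|\tau|\le2^{j_*}h_{j_*}=\delta_{j_*}$, we conclude that

$$|\hat\mu(\xi)|\lesssim\delta_{j_*}\approx h_{j_*}^{s/2}\approx|\xi|^{-s/2}.\qquad\square$$

## 3. The general construction

Fix $k,d,n$ and $s=k+\alpha$ as in Theorem 1. Thus $0\le\alpha<d\le k$. We use the scales of Section 1, with a large integer $L$.

**Convention.** Constants in $O(\cdot)$ depend only on $k,d,s$, and not on $L$. Constants in $\lesssim$ and $\approx$ may also depend on $L$.

Since $d\le\rho(k)$, the Hurwitz–Radon theorem [S] provides a bilinear map $(\tau,y)\mapsto J_\tau y$ from $\mathbb R^d\times\mathbb R^k$ to $\mathbb R^k$ with

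$$|J_\tau y|=|\tau||y|.\tag{4}$$

For $d=1$ it is scalar multiplication. Define the $d\times k$ matrix $B_y$ by $B_y^{\mathsf T}\tau=J_\tau y$. It is linear in $y$, and $\|B_y\|=|y|$.

### 3.1 Two finite choices

The first lemma will keep different sheets apart.

**Lemma 3.** *Fix $K\ge1$. If $L$ is large and $m\in\{\lfloor\lambda\rfloor,\lceil\lambda\rceil\}$, there is a map $\iota_m:[m]^k\to\mathbb R^d$ with*

$$|\iota_m(\omega)-\iota_m(\omega')|\ge K|\omega-\omega'|,\qquad|\iota_m(\omega)|\le L^2m/10.$$

*Proof.* The inequality $\alpha<d$ is equivalent to $\alpha(k/d-1)<k-\alpha$. So we can fix $\gamma>k/d$ with $\lambda^{\gamma-1}=o(L^2)$ as $L\to\infty$. Fix integers $p'\ge p\ge2$ with $(p')^d\ge p^k$ and $2p'\le p^\gamma$, and an injection $\phi:[p]^k\to[p']^d$ with $\phi(0)=0$.

Expand $\omega=\sum_ip^i\omega^{(i)}$ with $\omega^{(i)}\in[p]^k$, and put

$$\iota(\omega)=\sum_i(2p')^i\phi(\omega^{(i)}).$$

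Then $|\iota(\omega)|=O(m^\gamma)$. If $i$ is the highest place where $\omega$ and $\omega'$ differ, then

$$|\iota(\omega)-\iota(\omega')|_\infty\ge\tfrac12(2p')^i\ge|\omega-\omega'|_\infty/(2p).$$

Take $\iota_m=2p\sqrt k\,K\,\iota$. The size bound holds for large $L$ because $m^{\gamma-1}=o(L^2)$. $\square$

The second lemma will prevent the edges of the flat pieces from lining up.

**Lemma 4.** *Fix $C_0\ge1$. For every large integer $b$ there is a map $H_b:[b]^k\to\mathbb R^{k\times k}$, with $\|H_b(y)\|\le b/(20k)$, that has the following property. Let $\zeta,c\in\mathbb R^k$ and $G\in\mathbb R^{k\times k}$ with $|\zeta|,\|G\|\le C_0$. Suppose that $|\zeta|\ge1/C_0$, or that $G$ is invertible with $\|G^{-1}\|\le C_0$. Then*

$$\#\{y\in[b]^k:\ |H_b(y)^{\mathsf T}\zeta+Gy-c|\le C_0\}\le b^{1/8}.$$

*Proof.* In this proof $C$ denotes constants depending only on $k$ and $C_0$. Choose all entries of all $H_b(y)$ independently and uniformly in $[-b/(20k^2),\,b/(20k^2)]$.

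Only $|c|\le Cb$ is relevant. The set of admissible triples $(\zeta,G,c)$ with $|c|\le Cb$ contains a $1/b$-net of at most $b^C$ points. It suffices to prove the bound on this net, with the radius $C_0$ enlarged to a constant $C$.

Fix a triple in the net, and let $p_y$ be the probability that $y$ is counted. We claim that $\sum_yp_y\le C$.

If $|\zeta|\ge1/C_0$, the $k$ coordinates of $H_b(y)^{\mathsf T}\zeta$ are independent and have densities at most $C/b$. So $p_y\le Cb^{-k}$.

If $\|G^{-1}\|\le C_0$, we use the fact that the $H_b(y)$ all have the same law:

$$\sum_yp_y=\mathbb E\,\#\{y:\ |Gy+H_b(0)^{\mathsf T}\zeta-c|\le C\}\le C.$$

By independence, the probability that at least $r$ values of $y$ are counted is at most $C^r/r!$. For $r=\lceil b^{1/8}\rceil$ this decays faster than any power of $b$. A union bound over the net finishes the proof. $\square$

The constants $K$ and $C_0$ are specified in the proofs of Lemmas 5 and 6. They depend only on $k,d,s$. We then fix $L$ large.

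### 3.2 The measure

Let $\mathcal Y=\prod_{j\ge1}[b_j]^k$, with its uniform product measure $\mathbb P$ and coordinates $y_j$. Let $\mathcal P_j$ be the set of cylinders obtained by fixing $y_1,\dots,y_j$. Each has measure $\delta_j^k$. For a cylinder $P$, write $\mathcal P_i(P)=\{Q\in\mathcal P_i:Q\subset P\}$.

Split each digit as

$$y_j=m_jx_j+\omega_j,\qquad x_j\in[L]^k,\quad\omega_j\in[m_j]^k.$$

The $x_j$ give the position within a sheet, and the $\omega_j$ select the sheet. They are all independent. Define

$$Y_j=\sum_{i\le j}\delta_iy_i,\qquad A_j=I+\sum_{i\le j}\delta_iH_{b_i}(y_i),\qquad E_j=\begin{pmatrix}A_j\\B_{Y_j}A_j\end{pmatrix}.$$

These functions are constant on each $P\in\mathcal P_j$, and we write $Y_P,A_P,E_P$ for their values. The columns of $E_P$ span the graph of $B_{Y_P}$. For $i\ge j$,

$$|Y_i-Y_j|\le\sqrt k(\delta_j-\delta_i),\qquad\|A_i-A_j\|\le\frac{\delta_j}{10k},\qquad\|E_i-E_j\|=O(\delta_j).\tag{5}$$

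Let $\operatorname{par}(x)\in[2^k]$ label the residue class of $x\in\mathbb Z^k$ modulo $2\mathbb Z^k$. With $\mathbf e_1,\mathbf e_2,\dots$ denoting standard basis vectors, put

$$z_j=L^2m_j\operatorname{par}(x_j)\,\mathbf e_1+\iota_{m_j}(\omega_j)\in\mathbb R^d.$$

Since $h_{j-1}=L^2m_jh_j$, we have

$$|h_jz_j-h_{j-1}\operatorname{par}(x_j)\mathbf e_1|\le h_{j-1}/10.\tag{6}$$

The unperturbed parametrization is

$$\Gamma_0=\sum_{j\ge1}\big(\ell_jE_{j-1}x_j+h_j(0,z_j)\big):\ \mathcal Y\to\mathbb R^k\times\mathbb R^d.$$

We now add small translations. Put $N=2n+k^2+3$. Let $w_1,w_2,\dots$ list $N$ copies of each of $2^{-1}\mathbf e_1,\dots,2^{-1}\mathbf e_n$, then $N$ copies of each of $2^{-2}\mathbf e_1,\dots,2^{-2}\mathbf e_n$, and so on. The identity $\prod_{r\ge1}\cos(2^{-r}x)=\sin x/x$, applied to the largest coordinate of $\xi$, gives

$$\Pi_l(\xi):=\prod_{r>l}\cos(2\pi w_r\cdot\xi),\qquad|\Pi_l(\xi)|\lesssim\langle|w_l||\xi|\rangle^{-N}.\tag{7}$$

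Define $i(l)$ by $h_{i(l)+1}<|w_l|\le h_{i(l)}$. This function is nondecreasing. It takes each value $i\ge0$ at least once and $\lesssim1$ times.

Given signs $\varepsilon_l:\mathcal P_{i(l)}\to\{\pm1\}$, regarded as functions on $\mathcal Y$, set

$$\Gamma_l=\Gamma_0+\sum_{r\le l}\varepsilon_rw_r,\qquad\Gamma=\Gamma_\infty,\qquad\mu=\Gamma_*\mathbb P.$$

The map $\Gamma$ is continuous, so $\operatorname{supp}\mu=\Gamma(\mathcal Y)$ is compact. We show that (A) holds for every choice of signs, and that (F) holds for a suitable choice.

### 3.3 Regularity

Put $v_j=\sum_{i>j}L^{j-i}x_i$. Conditionally on any $P\in\mathcal P_j$, it is uniform on $[0,1]^k$. By (5), (6) and the definition of $w_r$,

$$\sum_{i>j}\ell_i|(E_{i-1}-E_j)x_i|+\sum_{i>j}h_i|z_i|+\sum_{r:\,i(r)\ge j}|w_r|=O(h_j).\tag{8}$$

Hence for $P\in\mathcal P_j$ and $0\le l\le\infty$ there is a point $c_{P,l}$ such that

$$\Gamma_l=c_{P,l}+\ell_jE_Pv_j+O(h_j)\quad\text{on }P.\tag{9}$$

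**Lemma 5.** *For every choice of signs, the images under $\Gamma$ of distinct cylinders in $\mathcal P_j$ are at distance $\gtrsim h_j$. Moreover, $\mu$ satisfies (A).*

*Proof.* For the first claim it suffices to consider distinct children $Q,Q'\in\mathcal P_j$ of one cylinder $P\in\mathcal P_{j-1}$. Let their last digits be $m_jx+\omega$ and $m_jx'+\omega'$. By (8), on $Q$ we have

$$\Gamma=c+\ell_jE_Px+h_j(0,z_j)+\ell_jE_Qv_j+O(h_j),$$

where $c$ depends only on $P$. The same holds on $Q'$. Take a point in each of $Q,Q'$, with $v_j$ equal to $v,v'$ respectively. Let $X$ be the difference of their images.

For any cylinder $R$, the linear map $\mathcal N_R(u,z)=z-B_{Y_R}u$ has norm $O(1)$ and satisfies $\mathcal N_RE_R=0$. There are three cases.

*Case 1: $\operatorname{par}(x)\ne\operatorname{par}(x')$.* By (5) and (6),

$$|\mathcal N_PX|\ge\tfrac45h_{j-1}-O(\ell_j\delta_{j-1})=\big(\tfrac45-O(1/L)\big)h_{j-1}.$$

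*Case 2: $x\ne x'$ and $\operatorname{par}(x)=\operatorname{par}(x')$.* Then $|x+v-x'-v'|\ge1$. The first $k$ coordinates of $X/\ell_j$ form the vector

$$A_P(x+v-x'-v')+(A_Q-A_P)v-(A_{Q'}-A_P)v'+O(\delta_j).$$

By (5), its length is at least $\frac9{10}-\frac2{10}-O(1/L)$.

*Case 3: $x=x'$ and $\omega\ne\omega'$.* Here $\mathcal N_QE_{Q'}=\delta_jB_{\omega'-\omega}A_{Q'}$. By Lemma 3,

$$|\mathcal N_QX|\ge h_j\big((K-2\sqrt k)|\omega-\omega'|-O(1)\big).$$

The $O(1)$ is independent of $K$ and $L$. We fix $K$ so that the right side is at least $h_j$.

In all cases $|X|\gtrsim h_j$ when $L$ is large.

Now let $\mathbf y\in P\in\mathcal P_j$. If $\Gamma(\mathbf y')$ is within a sufficiently small multiple of $h_j$ of $\Gamma(\mathbf y)$, then $\mathbf y'\in P$, and (9) gives $|v_j(\mathbf y')-v_j(\mathbf y)|\lesssim\delta_j$. The set of such $\mathbf y'$ has measure $\lesssim\delta_j^{2k}$.

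Conversely, the points $\mathbf y'\in P$ with $|v_j(\mathbf y')-v_j(\mathbf y)|\le\delta_j$ have measure $\gtrsim\delta_j^{2k}$. By (9), their images lie within $O(h_j)$ of $\Gamma(\mathbf y)$. Since $\delta_j^{2k}\approx h_j^s$ and $h_{j+1}\approx h_j$, (A) follows. $\square$

## 4. Resonance and a square function estimate

For a cylinder $P$ and $0\le l\le\infty$, write

$$F_l(P,\xi)=\int_Pe(\xi\cdot\Gamma_l)\,d\mathbb P.$$

For nonzero $\xi=(\eta,\tau)\in\mathbb R^k\times\mathbb R^d$, put

$$\zeta_P=\eta+J_\tau Y_P,\qquad\text{so that}\qquad E_P^{\mathsf T}\xi=A_P^{\mathsf T}\zeta_P.$$

Call $P\in\mathcal P_j$ *resonant* for $\xi$ if $|\zeta_P|\le2\sqrt k\,\delta_j|\tau|$. By (4) and (5), the parent of a resonant cylinder is resonant.

The points $Y_P$, $P\in\mathcal P_j$, are distinct elements of $\delta_j\mathbb Z^k$, and $|\zeta_P-\zeta_{P'}|=|\tau||Y_P-Y_{P'}|$. If $\tau=0$, no cylinder is resonant. Therefore

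$$\text{for each }\xi\ne0,\text{ each generation has }O(1)\text{ resonant cylinders.}\tag{10}$$

Call $P$ an *exit cylinder* for $\xi$ if it is not resonant, and either $P=\mathcal Y$ or its parent is resonant. For $P\in\mathcal P_j$ let

$$\Xi_P=\{\xi:\ h_j|\xi|\ge1\text{ and }P\text{ is an exit cylinder for }\xi\}.$$

We claim that

$$|E_Q^{\mathsf T}\xi|\approx\delta_j|\xi|\qquad\text{for all }\xi\in\Xi_P\text{ and all cylinders }Q\subset P.\tag{11}$$

Indeed, $|\zeta_Q-\zeta_P|\le\sqrt k\,\delta_j|\tau|\le|\zeta_P|/2$, so it suffices to estimate $|\zeta_P|$. If $j=0$, then $|\zeta_P|=|\eta|\approx|\xi|$. If $j\ge1$, then $\mathcal Y$ is resonant, so $|\xi|\approx|\tau|$. In this case

$$2\sqrt k\,\delta_j|\tau|<|\zeta_P|\le3\sqrt k\,\delta_{j-1}|\tau|,$$

and (11) follows.

**Lemma 6.** *For $\xi\ne0$, $P\in\mathcal P_j$, $i\ge j$ and $c\in\mathbb R^k$,*

$$\#\{Q\in\mathcal P_i(P):\ |E_Q^{\mathsf T}\xi-c|\le\delta_i|\xi|\}\lesssim(\delta_j/\delta_i)^{1/8}.$$

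*Proof.* We may assume $|\xi|=1$. If $Q$ is counted and $r\le i$, then by (5) the cylinder $R'\in\mathcal P_r$ containing $Q$ satisfies

$$|E_{R'}^{\mathsf T}\xi-c|=O(\delta_r).\tag{12}$$

Let $r\ge3$ and $R\in\mathcal P_{r-1}$. For the child $R'$ of $R$ with last digit $y$,

$$E_{R'}^{\mathsf T}\xi=E_R^{\mathsf T}\xi+\delta_r\big(H_{b_r}(y)^{\mathsf T}\zeta_R+A_R^{\mathsf T}J_\tau y\big)+O(\delta_{r-1}^2).$$

We have $\delta_{r-1}^2\le\delta_r$, because $b_1b_2\ge b_r$.

Put $G=A_R^{\mathsf T}J_\tau$. Both $|\zeta_R|$ and $\|G\|$ are $O(1)$. Since

$$1=|\xi|\le|\zeta_R|+(1+\sqrt k)|\tau|,$$

either $|\zeta_R|\ge\frac12$, or $\|G^{-1}\|=O(1)$ by (4). So Lemma 4 applies with a suitable $C_0=O(1)$. It shows that at most $b_r^{1/8}$ children of $R$ satisfy (12). Multiply these bounds over $j<r\le i$, using the trivial bound for $r\le2$. $\square$

**Lemma 7.** *Let $P\in\mathcal P_j$, $\xi\in\Xi_P$ and $i\ge j$. Put $T=h_j|\xi|$ and $t=h_i|\xi|$. Then*

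$$\sum_{Q\in\mathcal P_i(P)}|F_0(Q,\xi)|^2\lesssim|\xi|^{-s}\,T^{-1/8}\,t^{-3/8}\langle t\rangle^N.$$

*Proof.* **Step 1: all pieces of generation $i$ are affine images of one measure.** For $r>i$ put

$$\tilde A_r=(A_{r-1}-A_i)/\delta_i,\qquad\tilde Y_r=(Y_{r-1}-Y_i)/\delta_i.$$

Then

$$E_{r-1}-E_i=\delta_i\begin{pmatrix}\tilde A_r\\B_{Y_i}\tilde A_r+B_{\tilde Y_r}A_i+\delta_iB_{\tilde Y_r}\tilde A_r\end{pmatrix}.$$

Let $D=n+k^2$, and define $U:\mathcal Y\to\mathbb R^k\times(\mathbb R^k\otimes\mathbb R^k)\times\mathbb R^d=\mathbb R^D$ by

$$U=\sum_{r>i}\Big(L^{i-r}\tilde A_rx_r,\ \ L^{i-r}\tilde Y_r\otimes x_r,\ \ L^{i-r}\delta_iB_{\tilde Y_r}\tilde A_rx_r+\frac{h_r}{h_i}z_r\Big).$$

The term with index $r$ is $O(L^{i+1-r})$ and depends only on $y_{i+1},\dots,y_r$.

For $Q\in\mathcal P_i$ let $\Theta_Q:\mathbb R^D\to\mathbb R^n$ be the linear map determined by

$$\Theta_Q(u,\ y\otimes x,\ z)=(u,\ B_{Y_Q}u+B_yA_Qx+z).$$

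It has norm $O(1)$, and on $Q$,

$$\Gamma_0=\text{const}+\ell_iE_Qv_i+h_i\Theta_QU.$$

The pair $(v_i,U)$ is independent of $y_1,\dots,y_i$. Its law $\sigma$ is supported in a ball of radius $O(1)$ about the origin. Thus

$$|F_0(Q,\xi)|=\delta_i^k\,|\hat\sigma(\beta_Q,\Lambda_Q)|,\qquad\beta_Q=\ell_iE_Q^{\mathsf T}\xi,\quad\Lambda_Q=h_i\Theta_Q^{\mathsf T}\xi,\tag{13}$$

and $|\Lambda_Q|\lesssim t$.

**Step 2: Sobolev regularity along the sheets.** We claim that

$$\int_{\mathbb R^k}\langle\beta\rangle^{1/2}|\hat\sigma(\beta,\Lambda)|^2\,d\beta\lesssim\langle\Lambda\rangle^2.\tag{14}$$

The function $\hat\sigma(\cdot,\Lambda)$ is the Fourier transform of

$$f(v)=\mathbf 1_{[0,1]^k}(v)\,\mathbb E[e(\Lambda\cdot U)\mid v_i=v].$$

Define $f_p$ in the same way, using only the first $p$ terms of $U$. Then $f_0=\mathbf 1_{[0,1]^k}$ and $f_p\to f$ in $L^\infty$. The difference $f_p-f_{p-1}$ is constant on $L$-adic cubes of side $L^{-p}$, and its size is $\lesssim|\Lambda|L^{-p}$.

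If $g$ is supported in $[0,1]^k$ and is constant on such cubes, then

$$\|g(\cdot+u)-g\|_2^2\lesssim\|g\|_\infty^2\min(1,L^p|u|).$$

Integrating against $|u|^{-k-1/2}du$ gives $\|g\|_{H^{1/4}}\lesssim L^{p/4}\|g\|_\infty$. Summing over $p$ gives $\|f\|_{H^{1/4}}\lesssim\langle\Lambda\rangle$, which is (14).

**Step 3: sampling.** By Lemma 6, a ball of radius $t$ contains $\beta_Q$ for $\lesssim(\delta_j/\delta_i)^{1/8}\le(T/t)^{1/8}$ cylinders $Q\in\mathcal P_i(P)$. So for a unit ball the count is $\lesssim\mathcal M$, where

$$\mathcal M=(1+t^{-k})(T/t)^{1/8}.$$

Let $\chi$ be a fixed smooth cutoff equal to $1$ on the ball supporting $\sigma$. From $\hat\sigma=\hat\sigma*\hat\chi$, Cauchy–Schwarz and $|\Lambda_Q|\lesssim t$, we get

$$|\hat\sigma(\beta_Q,\Lambda_Q)|^2\lesssim\langle t\rangle^{D+3}\iint|\hat\sigma(\beta,\Lambda)|^2\langle\beta-\beta_Q\rangle^{-k-2}\langle\Lambda\rangle^{-D-3}\,d\beta\,d\Lambda.$$

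Also $\sum_Q\langle\beta_Q\rangle^{1/2}\langle\beta-\beta_Q\rangle^{-k-2}\lesssim\mathcal M\langle\beta\rangle^{1/2}$. With (14), this gives

$$\sum_{Q\in\mathcal P_i(P)}\langle\beta_Q\rangle^{1/2}|\hat\sigma(\beta_Q,\Lambda_Q)|^2\lesssim\mathcal M\langle t\rangle^{D+3}.$$

By (11) and the inequality $h_i/h_j\le(\ell_i/\ell_j)^2$,

$$|\beta_Q|\approx(\ell_i/\ell_j)T\ge(tT)^{1/2}.$$

Finally, $\delta_i^{2k}\approx t^s|\xi|^{-s}$ by (1). So (13) yields

$$\sum_Q|F_0(Q,\xi)|^2\lesssim|\xi|^{-s}\,t^s(1+t^{-k})\,(T/t)^{1/8}(tT)^{-1/4}\langle t\rangle^{D+3}.$$

Since $k\le s<n$, we have $t^s(1+t^{-k})\lesssim\langle t\rangle^n$. As $n+D+3=N$, the lemma follows. $\square$

## 5. Choosing the signs

We need square-root cancellation inside every cylinder at once. The loss must depend only on the depth below that cylinder, and not on its generation. A union bound over all cylinders would not give this, so we condition on good events from the leaves upward.

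**Lemma 8.** *Fix $i\ge0$. Suppose that each $P\in\mathcal P_j$ with $j<i$ carries a countable family $\mathcal C_P$ of pairs $(c,\vartheta)$, where $c\in\mathbb C^{\mathcal P_i(P)}$, $\vartheta>0$ and*

$$\sum_{(c,\vartheta)\in\mathcal C_P}4\exp(-\vartheta^2/8)\le2^{-(i-j)-1}.$$

*Then there is $\varepsilon:\mathcal P_i\to\{\pm1\}$ such that, for all such $P$ and all $(c,\vartheta)\in\mathcal C_P$,*

$$\Big|\sum_{Q\in\mathcal P_i(P)}\varepsilon(Q)c_Q\Big|\le\vartheta\|c\|_2.$$

*Proof.* Put $V_m=\prod_{r=1}^m(1-2^{-r-1})^{-1}\le2$. By induction on $m$, we construct for each $P\in\mathcal P_{i-m}$ a random sign vector $\varepsilon$ on $\mathcal P_i(P)$ with three properties:

1. Its law is invariant under $\varepsilon\mapsto-\varepsilon$.
2. It always satisfies the constraints attached to $P$ and to the subcylinders of $P$.
3. $\mathbb E\exp(u\cdot\varepsilon)\le\exp(V_m|u|^2/2)$ for all real vectors $u$.

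For $m=0$, take a uniform sign.

For $m\ge1$, concatenate independent vectors already constructed for the children of $P$. The result is symmetric, satisfies all constraints strictly below $P$, and has property 3 with $V_{m-1}$.

Apply Chernoff's bound to real and imaginary parts. It shows that a constraint $(c,\vartheta)\in\mathcal C_P$ fails with probability at most $4\exp(-\vartheta^2/8)$. So the event $\mathcal G$ that all these constraints hold has probability $p\ge1-2^{-m-1}$. This event is symmetric.

Condition on $\mathcal G$. Properties 1 and 2 then hold. By symmetry, the nonnegativity of $\cosh-1$, and Bernoulli's inequality,

$$\begin{aligned}\mathbb E[\exp(u\cdot\varepsilon)\mid\mathcal G]&=1+\mathbb E[\cosh(u\cdot\varepsilon)-1\mid\mathcal G]\\&\le1+p^{-1}\big(\exp(V_{m-1}|u|^2/2)-1\big)\\&\le\exp\big(p^{-1}V_{m-1}|u|^2/2\big).\end{aligned}$$

This gives property 3. Any outcome of the vector constructed for $P=\mathcal Y$ proves the lemma. $\square$

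**Proposition 9.** *The signs $\varepsilon_l$ can be chosen so that, for all $j\ge0$, $P\in\mathcal P_j$ and $\xi\in\Xi_P$,*

$$|F_\infty(P,\xi)|\lesssim|\xi|^{-s/2}(h_j|\xi|)^{-1/20}.$$

*Proof.* **Step 1: the choice.** Suppose that $\varepsilon_1,\dots,\varepsilon_{l-1}$ have been chosen, and let $i=i(l)$. For $P\in\mathcal P_j$ with $j<i$, put

$$\Delta_l(P,\xi)=\sum_{Q\in\mathcal P_i(P)}\varepsilon_l(Q)F_{l-1}(Q,\xi)=\int_P\varepsilon_l\,e(\xi\cdot\Gamma_{l-1})\,d\mathbb P.$$

The difference $\Gamma_{l-1}-\Gamma_0$ is constant on each $Q\in\mathcal P_i$. Hence $|F_{l-1}(Q,\xi)|=|F_0(Q,\xi)|$, and Lemma 7 applies to the coefficients of this sum.

Define a norm on $\mathbb R^n$ by

$$\|\xi\|_P=\ell_j|E_P^{\mathsf T}\xi|+h_j|\xi|.$$

After removing the factor $e(\xi\cdot c_{P,l-1})$, (9) shows that, whatever $\varepsilon_l$ is,

$$\big|\,|\Delta_l(P,\xi)|-|\Delta_l(P,\xi')|\,\big|\lesssim\delta_j^k\|\xi-\xi'\|_P.\tag{15}$$

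By (11), $\|\xi\|_P\approx h_j|\xi|$ on $\Xi_P$. For each integer $p\ge0$, choose a maximal $2^{-np}$-separated subset, in the norm $\|\cdot\|_P$, of

$$\{\xi\in\Xi_P:\ 2^p\le h_j|\xi|<2^{p+1}\}.$$

By volume comparison it has $\lesssim2^{n(n+1)p}$ points, uniformly in $P$.

For each point $\xi'$ of this net, put into $\mathcal C_P$ the pair

$$c=(F_{l-1}(Q,\xi'))_{Q\in\mathcal P_i(P)},\qquad\vartheta=C_1(p+i-j).$$

The hypothesis of Lemma 8 holds if $C_1$ is large, depending only on $k,d,s,L$. Let $\varepsilon_l$ be given by that lemma.

Let $\xi\in\Xi_P$, $T=h_j|\xi|$ and $t=h_i|\xi|$. Approximate $\xi$ by a net point $\xi'$ with the same value of $p$. Then $|\xi'|\approx|\xi|$. Since $2^p\le T$ and $4^{i-j}\le T/t$, Lemma 7 and (15) give

$$|\Delta_l(P,\xi)|\lesssim(1+\log T+|\log t|)\,|\xi|^{-s/2}T^{-1/16}t^{-3/16}\langle t\rangle^{N/2}+\delta_j^kT^{-n}.$$

By (1), and since $n\ge2$ and $T\ge1$,

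$$\delta_j^kT^{-n}\approx|\xi|^{-s/2}T^{s/2-n}\le|\xi|^{-s/2}T^{-1}.\tag{16}$$

Absorbing the logarithms, we obtain

$$|\Delta_l(P,\xi)|\lesssim|\xi|^{-s/2}\,T^{-1/20}\,t^{-1/2}\langle t\rangle^{N-1}.\tag{17}$$

**Step 2: summation.** Fix $P\in\mathcal P_j$ and $\xi\in\Xi_P$, and omit them from the notation. Let $l_0$ be the last index with $i(l_0)=j$. For $l>l_0$,

$$F_l=\cos(2\pi w_l\cdot\xi)F_{l-1}-\mathrm i\sin(2\pi w_l\cdot\xi)\Delta_l.$$

Multiply by $\Pi_l$ and use $\Pi_{l-1}=\cos(2\pi w_l\cdot\xi)\Pi_l$. The resulting identities telescope. Since $\Pi_l\to1$ and $F_l\to F_\infty$,

$$F_\infty=\Pi_{l_0}F_{l_0}-\mathrm i\sum_{l>l_0}\Pi_l\sin(2\pi w_l\cdot\xi)\,\Delta_l.$$

By (7) and (16), the first term is $\lesssim T^{-N}\delta_j^k\lesssim|\xi|^{-s/2}T^{-1}$.

In the sum, put $t=h_{i(l)}|\xi|\approx|w_l||\xi|$. By (7),

$$|\Pi_l\sin(2\pi w_l\cdot\xi)|\lesssim\langle t\rangle^{-N}\min(1,t).$$

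By (17), the $l$th term is therefore

$$\lesssim|\xi|^{-s/2}T^{-1/20}\min(t^{1/2},t^{-3/2}).$$

Each generation occurs for $\lesssim1$ values of $l$, and $t$ decreases by a factor of at least $4$ from one generation to the next. So the sum is $\lesssim|\xi|^{-s/2}T^{-1/20}$. $\square$

## 6. Proof of Theorem 1

Choose the signs by Proposition 9. Lemma 5 gives (A).

**Fourier decay.** It suffices to treat $|\xi|\ge1$. Let $j_*$ be the largest $j$ with $h_j|\xi|\ge1$. Then $\mathcal Y$ is the disjoint union of the resonant cylinders of generation $j_*$ and the exit cylinders of generations $0,\dots,j_*$.

By (10), there are $O(1)$ of the former, and $\lesssim1$ of the latter in each generation. Bound the former by their mass and the latter by Proposition 9. With (1), this gives

$$|\hat\mu(\xi)|\lesssim\delta_{j_*}^k+|\xi|^{-s/2}\sum_{j\le j_*}(h_j|\xi|)^{-1/20}\lesssim|\xi|^{-s/2}.$$

This is (F).

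**Restriction.** For $q\ge(4n-2s)/s$, (R) follows from the Mockenhaupt–Mitsis–Bak–Seeger theorem stated in the introduction.

For the converse we use Knapp's argument. Let $P\in\mathcal P_j$ and $f=\mathbf 1_{\Gamma(P)}$. By Lemma 5, $\widehat{f\mu}=F_\infty(P,\cdot)$ and $\|f\|_{L^2(\mu)}=\delta_j^{k/2}$. By (9), there is a small constant $c>0$ such that $|\widehat{f\mu}|\ge\delta_j^k/2$ on the set

$$\{(\eta,\tau):\ |\tau|\le c/h_j,\ \ |\eta+J_\tau Y_P|\le c/\ell_j\}.$$

This set has volume $\approx\ell_j^{-k}h_j^{-d}=\delta_j^kh_j^{-n}$. By (1), estimate (R) therefore forces

$$h_j^{s/2}\,h_j^{(s/2-n)/q}\lesssim h_j^{s/4}\qquad\text{for all }j.$$

Letting $j\to\infty$ gives $q\ge(4n-2s)/s$. $\square$

## 7. What remains open

Our examples need flat pieces of unbounded aspect ratio, so the method requires $s\ge1$. The Radon–Hurwitz condition is what provides the bounded count (10). Radon–Hurwitz numbers also govern the possible codimensions of smooth Salem submanifolds [D]. I do not know whether any such restriction is necessary for (A) and (F). The first undecided cases are $0<s<1$ in $\mathbb R$ and $\mathbb R^2$, and $s<2$ in $\mathbb R^3$.
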